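\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref,cleveref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\IndSub}{\#\mathrm{IndSub}}
\newcommand{\sW}{\#\mathrm{W}[1]}
\DeclareMathOperator{\inj}{inj}

\title{A dichotomy for counting small induced subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that counting $k$-vertex induced subgraphs with a computable property is fixed-parameter tractable if the monomials of the property have bounded vertex cover number, and $\sW$-hard otherwise. This confirms a conjecture of Curticapean, D\"oring and Neuen. We also obtain an optimal lower bound on the running time in terms of the vertex cover number, and extend the dichotomy to invariants with boundedly many values and to relational structures.
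\end{abstract}

\section{Introduction} \label{sec:introduction}

A theorem of Curticapean, Dell and Marx~\cite{CDM} states that for every computable graph property $\Phi$, the problem $\IndSub(\Phi)$ is either fixed-parameter tractable or $\sW$-hard. The terms have the following meaning:
\begin{itemize}
\item A \emph{graph invariant} is a rational-valued function on graphs which is constant on isomorphism classes. A \emph{graph property} is a $\{0,1\}$-valued invariant.
\item In the problem $\IndSub(\Phi)$, introduced by Jerrum and Meeks~\cite{JM}, we are given an $n$-vertex graph $G$ and an integer $k$, and have to compute the sum of $\Phi(G[X])$ over all sets $X$ of $k$ vertices.
\item The problem is \emph{fixed-parameter tractable} if it can be solved in time $f(k)n^{O(1)}$ for a computable $f$. It is \emph{$\sW$-hard} if counting $k$-cliques reduces to it by a parameterized Turing reduction.
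\end{itemize}

Which properties are the tractable ones? The criterion in~\cite{CDM} depends on which terms cancel in an expansion into homomorphism counts, and these cancellations are difficult to control. It was long expected that the problem is hard unless $\Phi$ is constant on $k$-vertex graphs for all large $k$~\cite{DRSW,RSW}. This was verified for monotone properties~\cite{RSW}, hereditary properties~\cite{FR}, edge-monotone properties~\cite{DMW}, and several other classes~\cite{DRSW,CN}. Curticapean, D\"oring and Neuen~\cite{CDN} then refuted it, by showing that the \emph{scorpions} of Best, van Emde Boas and Lenstra~\cite{BEL} can be counted in time $O(n^4)$ for every $k$.

The counterexample is explained by the polynomial representing the property. Identify a graph on $[k]$ with its set of edges, and let $\Phi_k$ be the restriction of $\Phi$ to such graphs. It has a unique multilinear expansion
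\[
 \Phi_k(x) = \sum_{H \subseteq \binom{[k]}{2}} \widehat\Phi(H) \prod_{e \in H} x_e .
\]
We call $H$ a \emph{monomial} of $\Phi_k$ if $\widehat\Phi(H) \neq 0$, and we let $\tau(\Phi_k)$ be the largest vertex cover number of a monomial. Counting is easy when $\tau(\Phi_k)$ is bounded, as it is for scorpions. The corrected conjecture of~\cite{CDN} is that all other properties are hard. As far as we know, it has remained open.

We prove this conjecture, and we also express the criterion without reference to polynomials. Say that a pair of vertices is \emph{pivotal} for a graph if toggling its adjacency changes the value of $\Phi$.

\begin{theorem} \label{thm:main}
Let $\Phi$ be a computable graph property.

If $\tau(\Phi_k)$ is bounded then $\IndSub(\Phi)$ is fixed-parameter tractable, and it can be solved in polynomial time if $\Phi$ can be evaluated in polynomial time.

Conversely, if $\tau(\Phi_k)$ is unbounded then $\IndSub(\Phi)$ is $\sW$-hard.

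The second case occurs if and only if there are graphs with arbitrarily many pairwise disjoint pivotal pairs.
\end{theorem}

For example, every edge of a path is pivotal for connectivity, and this alone shows that counting connected induced subgraphs is hard, a result of~\cite{JM}.

The algorithmic part of \Cref{thm:main} uses standard techniques, and hardness is known when the monomials have unbounded treewidth~\cite{DRSW,DMW,CN}. What is new is that there is nothing in between. If a property has a monomial with a large matching, then it also has a monomial with a dense subgraph.

\paragraph{Running time} Our proof is quantitative. It gives the following lower bound under the exponential time hypothesis (ETH). All logarithms are to base $2$.

\begin{theorem} \label{thm:main-eth}
Assuming ETH, there are constants $\alpha,\tau_0 > 0$ such that the following holds. If $\Phi$ is a graph property and $k$ satisfies $\tau(\Phi_k) \geq \tau_0$, then $k$-vertex induced subgraphs satisfying $\Phi$ cannot be counted in time $O(n^{\alpha \log \tau(\Phi_k)})$.

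Conversely, for all $s \geq 2$ and $k \geq 2^s + 2s$ there is a property with $\tau(\Phi_k) \geq 2^{s-1}-1$ for which they can be counted in time $O(n^{2s+4})$.
\end{theorem}

\paragraph{Invariants with few values} We prove \Cref{thm:main} for all invariants with a bounded number of values. This is exactly as far as the criterion extends.

\begin{theorem} \label{thm:main-A}
Let $a \geq 2$. \Cref{thm:main} holds for every computable graph invariant $\Phi$ such that each $\Phi_k$ takes at most $a$ values.

Conversely, let $a(k) \geq 1$ be computable, nondecreasing and unbounded. There is a computable invariant $\Phi$ such that $\Phi_k$ takes at most $a(k)$ values, $\tau(\Phi_k)$ is unbounded, and $\IndSub(\Phi)$ is fixed-parameter tractable.
\end{theorem}

\paragraph{Relational structures} Fix a finite signature, in which every relation is a set of $r$-tuples or a set of $r$-sets for some $r \geq 1$. This covers digraphs, colored graphs and uniform hypergraphs. A structure is a set of \emph{atoms}, each stating that a tuple or set belongs to a relation. Its \emph{Gaifman graph} joins two vertices if they appear in a common atom. An invariant of structures on $[k]$ is a multilinear polynomial in the atoms, and we let $\tau(\Phi_k)$ be the largest vertex cover number of the Gaifman graph of a monomial.

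\begin{theorem} \label{thm:main-structures}
Let $a \geq 2$, and let $\Phi$ be a computable invariant of structures over a fixed finite signature such that each $\Phi_k$ takes at most $a$ values.

If $\tau(\Phi_k)$ is bounded then $\IndSub(\Phi)$ is fixed-parameter tractable. Otherwise it is $\sW$-hard.
\end{theorem}

\paragraph{Method} Our argument resembles the one which Filmus~\cite{Filmus} used to find the junta threshold on the slice. There, a finite range forces the coefficients of a low degree function to be quantized. A large disjoint family of nonzero terms is then made homogeneous, and a large homogeneous family turns out to be incompatible with a finite range.

In our setting the disjoint family is a matching of size $\nu$ inside a monomial. The degree is no longer bounded, so we cannot use Ramsey's theorem as in~\cite{Filmus}. Instead we obtain homogeneity from isomorphism invariance, by restricting $\Phi_k$ to at most $3\nu$ vertices in a way that keeps $\nu$ of them interchangeable. This produces $\nu!$ copies of the matching. If the monomials are sparse then the restriction has degree $O(\nu)$, and quantization leaves room for only $2^{O(\nu)}$ copies.

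Tools from the analysis of Boolean functions were brought to $\IndSub(\Phi)$ by Curticapean and Neuen~\cite{CN}, whose work is the closest to ours in technique.

\paragraph{Structure of the paper} \Cref{sec:prel} fixes notation and lists the results that we quote. The theorems are proved in \Cref{sec:main}, and \Cref{sec:remarks} discusses two open questions.

\section{Preliminaries} \label{sec:prel}

\paragraph{Monomials} Let $E$ be a finite set. We identify $\{0,1\}^E$ with the subsets of $E$, and write $x_S = \prod_{e \in S} x_e$. Every $f\colon \{0,1\}^E \to \mathbb{Q}$ has a unique expansion $f = \sum_H \widehat f(H) x_H$, given by
\begin{equation} \label{eq:mobius}
 \widehat f(H) = \sum_{S \subseteq H} (-1)^{|H|-|S|} f(S).
\end{equation}
The \emph{monomials} of $f$ are the sets $H$ with $\widehat f(H) \neq 0$, and the \emph{degree} of $f$ is the largest size of a monomial.

A \emph{restriction} of $f$ to $K \subseteq E$ is a function $g(S) = f(S \cup B)$ on the subsets of $K$, where the \emph{background} $B \subseteq E \setminus K$ is fixed.

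\begin{lemma} \label{lem:restriction}
Every monomial of a restriction of $f$ is contained in a monomial of $f$.

Conversely, if $H$ is a monomial of $f$ and $K \subseteq E$, then $H \cap K$ is a monomial of some restriction of $f$ to $K$ whose background is contained in $H \setminus K$.
\end{lemma}
\begin{proof}
The first claim follows by substituting the background into the expansion of $f$. For the second, set all variables outside $H \cup K$ to zero. The coefficient of $x_{H \cap K}$ is now a multilinear polynomial in the variables of $H \setminus K$. Its top coefficient is $\widehat f(H) \neq 0$, so it is nonzero on some Boolean input.
\end{proof}

\paragraph{Level sets} Suppose that $g$ has degree at most $d$ and takes at most $a$ values. As in~\cite{Filmus}, Lagrange interpolation writes the indicator of each level set of $g$ as a polynomial in $g$ of degree at most $a-1$. These \emph{level indicators} are therefore Boolean functions of degree at most $(a-1)d$, and $g$ is a linear combination of them.

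\paragraph{Sensitivity} The \emph{sensitivity} $s(h)$ of a Boolean function $h$ is the maximum, over all inputs, of the number of variables whose individual flip changes the value of $h$.

\begin{theorem}[\cite{NS,Huang}] \label{thm:sensitivity}
Every Boolean function $h$ satisfies $s(h) \leq 2\deg(h)^2$ and $\deg(h) \leq s(h)^2$.
\end{theorem}

\paragraph{Matchings and density} The \emph{density} of a graph $H$ is the maximum of $|H[U]|/|U|$ over all nonempty vertex sets $U$, where $|H[U]|$ is the number of edges inside $U$. The density is at most the treewidth.

We let $\nu(\Phi_k)$ and $\delta(\Phi_k)$ be the largest matching number and the largest density of a monomial of $\Phi_k$. We let $\pi(\Phi_k)$ be the largest number of pairwise disjoint pivotal pairs of a single $k$-vertex graph. All these parameters, as well as $\tau(\Phi_k)$, are zero when $\Phi_k$ is constant. Since the endpoints of a maximum matching form a vertex cover,
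\[
 \nu(\Phi_k) \leq \tau(\Phi_k) \leq 2\nu(\Phi_k).
\]

\paragraph{Colorful copies} Let $H$ be a graph on $[k]$. An \emph{$H$-colored graph} is a graph whose vertices are partitioned into classes $V_1,\ldots,V_k$, with edges between $V_i$ and $V_j$ only when $ij \in H$. A \emph{colorful copy} of $H$ is a choice of $v_i \in V_i$ for all $i$ such that $v_iv_j$ is an edge whenever $ij \in H$. We need two hardness results.

\begin{theorem}[\cite{DJ,CM}] \label{thm:colorful}
Let $\mathcal{H}$ be a recursively enumerable class of graphs of unbounded treewidth. Given $H \in \mathcal{H}$ and an $H$-colored graph, it is $\sW$-hard to count the colorful copies of $H$, where the parameter is the number of vertices of $H$.
\end{theorem}

\begin{theorem}[\cite{CDNW}] \label{thm:colorful-eth}
Assuming ETH, there are constants $\beta,d_0 > 0$ such that the following holds for every fixed graph $H$ of average degree $d \geq d_0$. No algorithm decides in time $O(n^{\beta d})$ whether an $n$-vertex $H$-colored graph contains a colorful copy of $H$.
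\end{theorem}

\section{Main theorems} \label{sec:main}

Our results on graphs all come from the following structure theorem, which involves no complexity assumptions.

\begin{theorem} \label{thm:main-body}
Let $a \geq 2$, and let $\Phi$ be a graph invariant such that $\Phi_k$ takes at most $a$ values. Then
\[
 \tau(\Phi_k) \leq 6 \cdot 2^{9(a-1)\delta(\Phi_k)}.
\]

Conversely, for all $s \geq 2$ and $k \geq 2^s+2s$ there is a graph property $\Phi$ with $\delta(\Phi_k) \leq 2s+3$ and $\tau(\Phi_k) \geq 2^{s-1}-1$. The $k$-vertex induced subgraphs satisfying $\Phi$ can be counted in time $O(n^{2s+4})$.
\end{theorem}

We begin with the converse, which shows where the exponential comes from. It combines a variant of the scorpion with the idea behind the address function of Nisan and Szegedy~\cite{NS}.

An \emph{$s$-frame} of a graph is a triple $(b,Z,Y)$ such that:
\begin{enumerate}
\item $b$ is a vertex with exactly $s$ non-neighbors (not counting $b$ itself), and $Z$ is the set of these non-neighbors.
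\item $Y$ is the set of neighbors of $b$ which have no neighbor in $Z$.
\item $|Y| = s+1$, and every vertex of $Y$ has degree $1$.
\end{enumerate}
In a graph with at least $s+3$ vertices and an $s$-frame $(b,Z,Y)$, every vertex other than $b$ has more than $s$ non-neighbors. The frame is therefore unique. Each vertex outside the frame has a nonempty \emph{label}, namely its set of neighbors in $Z$. Toggling a pair of labeled vertices affects neither the frame nor the labels.

\begin{proof}[Proof of converse part of \Cref{thm:main-body}]
Let $\Phi$ accept a graph if it has an $s$-frame $(b,Z,Y)$, every nonempty $L \subsetneq Z$ is the label of exactly one vertex $v_L$, and $v_L$ is adjacent to $v_{Z \setminus L}$ for all such $L$. The frame and the vertices $v_L$ account for $2^s+2s$ vertices, and all other vertices have label $Z$.

An accepted graph determines $b$, $Z$, $Y$ and the vertices $v_L$. Hence $\Phi_k$ is a sum, over all choices of these data, of products of terms $x_e$ and $1-x_e$. In each product, every pair $e$ either meets the $2s+2$ vertices of the frame or belongs to the matching $M$ formed by the pairs $v_Lv_{Z \setminus L}$. It follows that $\delta(\Phi_k) \leq 2s+3$.

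Restrict $\Phi_k$ to $M$, using the rest of an accepted graph as the background. The result is $x_M$. By \Cref{lem:restriction}, some monomial of $\Phi_k$ contains $M$, and so $\tau(\Phi_k) \geq |M| = 2^{s-1}-1$.

To count in a graph $G$, we go over the $O(n^{2s+2})$ triples $(b,Z,Y)$ which form an $s$-frame of the subgraph that they induce. For nonempty $L \subseteq Z$, let $V_L$ consist of the vertices outside the triple which are adjacent to $b$, have no neighbor in $Y$, and have neighborhood $L$ in $Z$. The number of accepted $k$-sets with this frame is
\[
 \binom{|V_Z|}{k-2^s-2s} \prod_{\{L,Z \setminus L\}} e(V_L,V_{Z \setminus L}),
\]
where the product is over the partitions of $Z$ into two nonempty parts, and $e(\cdot,\cdot)$ counts edges between two sets. This number can be computed in time $O(n^2)$.
\end{proof}

The main part of \Cref{thm:main-body} is proved in \Cref{sec:quantization,sec:localization,sec:conclusion}. To deduce the theorems of the introduction we need three more lemmas. The first is proved in \Cref{sec:pivotal}. The other two are essentially known~\cite{CM,DRSW,DMW,CN,CDN}, and we include their proofs in \Cref{sec:algorithms}.

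\begin{lemma} \label{lem:pivotal}
If $\Phi_k$ takes at most $a$ values then $\nu(\Phi_k) \leq \pi(\Phi_k)^2$ and $\pi(\Phi_k) \leq 2(a-1)^2\nu(\Phi_k)^2$.
\end{lemma}

\begin{lemma} \label{lem:algorithm}
Fix $t$, and let $\Phi$ be an invariant with $\tau(\Phi_k) \leq t$ for all $k$. Then $\IndSub(\Phi)$ can be solved by evaluating $\Phi$ on $k^{O(1)}$ graphs with $k$ vertices, followed by a polynomial time computation.
\end{lemma}

\begin{lemma} \label{lem:reduction}
Let $H$ be a monomial of $\Phi_k$, and let $G$ be an $H$-colored graph. The number of colorful copies of $H$ in $G$ can be computed from $2^{k+|H|}$ instances of $\IndSub(\Phi)$ with parameter $k$, each obtained from $G$ by deleting some classes and the edges between some pairs of classes.
\end{lemma}

\begin{proof}[Proof of \Cref{thm:main,thm:main-A}]
Suppose that each $\Phi_k$ takes at most $a$ values; \Cref{thm:main} is the case $a = 2$. If $\tau(\Phi_k)$ is bounded then we apply \Cref{lem:algorithm}. Otherwise, $\delta(\Phi_k)$ is unbounded by \Cref{thm:main-body}. The monomials of the functions $\Phi_k$ then form a decidable class of unbounded treewidth, and hardness follows from \Cref{thm:colorful} and \Cref{lem:reduction}. The statement about pivotal pairs follows from \Cref{lem:pivotal}.

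It remains to construct the invariant in the converse part of \Cref{thm:main-A}. Let $j = j(k)$ be the largest even $j \geq 2$ such that $j+6 \leq k$ and $2 \cdot j!+1 \leq a(k)$. If there is no such $j$, let $\Phi_k = 0$. Suppose that a $k$-vertex graph has a $2$-frame and exactly $j$ vertices whose label is a singleton. Then $\Phi$ is the determinant of the adjacency matrix of the subgraph induced by these $j$ vertices. On all other graphs $\Phi$ is zero. Thus $\Phi_k$ takes at most $2 \cdot j! + 1$ values.

Take such a graph in which the $j$ vertices are independent, and restrict $\Phi_k$ to a perfect matching $M$ on them. The result is $\pm x_M$, and so $\tau(\Phi_k) \geq j/2$, which is unbounded.

To solve $\IndSub(\Phi)$, we go over all triples $(b,Z,Y)$ as in the preceding proof, with $Z = \{z,z'\}$. A triple contributes $\binom{|V_Z|}{k-j-6}$ times the sum of all principal $j \times j$ minors of the adjacency matrix of $G[V_{\{z\}} \cup V_{\{z'\}}]$. Up to sign, this sum is a coefficient of the characteristic polynomial, which can be computed in polynomial time.
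\end{proof}

\begin{proof}[Proof of \Cref{thm:main-eth}]
Let $\tau = \tau(\Phi_k)$ be large. By \Cref{thm:main-body}, some monomial $H$ has a subgraph $H'$ of average degree at least $2(\log\tau - 3)/9 \geq (\log \tau)/9$.

Given an $H'$-colored graph, add a singleton class for every vertex of $H$ outside $H'$. For every edge of $H$ outside $H'$, add all edges between the two corresponding classes. The colorful copies of $H$ in the new graph correspond to the colorful copies of $H'$ in the old one. The lower bound now follows from \Cref{thm:colorful-eth} and \Cref{lem:reduction}, with $\alpha = \beta/9$ and $\tau_0$ large enough. The converse is contained in \Cref{thm:main-body}.
\end{proof}

\subsection{Quantization} \label{sec:quantization}

We first show that a function with few values has few monomials, however many variables it has. For Boolean functions this is a standard consequence of the granularity of the Fourier coefficients; see~\cite{NS,ODonnell}.

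\begin{lemma} \label{lem:quantization}
Let $g\colon \{0,1\}^K \to \mathbb{Q}$ have degree $d \geq 1$ and take at most $a$ values. At most $8^{(a-1)d}$ subsets of $K$ are contained in monomials of $g$.
\end{lemma}
\begin{proof}
Let $\chi_T(x) = (-1)^{\sum_{e \in T} x_e}$. The functions $\chi_T$ form an orthonormal basis with respect to the uniform measure, and we refer to coefficients in this basis as Fourier coefficients. The two bases are related by
\begin{equation} \label{eq:bases}
 x_S = 2^{-|S|} \sum_{T \subseteq S} (-1)^{|T|} \chi_T.
\end{equation}

Let $h$ be a level indicator of $g$. Its degree is at most $D = (a-1)d$, and the coefficients $\widehat h(S)$ are integers by~\eqref{eq:mobius}. By~\eqref{eq:bases}, all Fourier coefficients of $h$ are integer multiples of $2^{-D}$. Their squares sum to $\mathbb{E}[h^2] \leq 1$, and so at most $4^D$ of them are nonzero.

The level indicators sum to $1$, so $g$ is a constant plus a linear combination of at most $a-1$ of them. Hence at most $(a-1)4^D$ nonempty sets carry a nonzero Fourier coefficient of $g$.

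If $S$ is an inclusion-maximal monomial of $g$, then $S$ is nonempty, and by~\eqref{eq:bases} its Fourier coefficient is $(-1/2)^{|S|}\widehat g(S) \neq 0$. There are thus at most $(a-1)4^D$ maximal monomials, each with at most $2^d$ subsets. Since $a-1 \leq 2^{(a-2)d}$, the total is at most $2^{(a-1)d}4^D = 8^{(a-1)d}$.
\end{proof}

\subsection{Localization} \label{sec:localization}

When the monomials of $\Phi_k$ are sparse, its degree can still be linear in $k$, while the matching we start from may be much smaller than $k$. We therefore pass to a restriction which involves few vertices. An arbitrary background would destroy the symmetry, so we look for vertices which can be left isolated in the background.

\begin{lemma} \label{lem:matching}
Let $M$ be a maximum matching of a graph $H$, and let $\nu = |M|$. There is a set $A$, consisting of one endpoint of each edge of $M$, such that $A$ and its neighbors comprise at most $3\nu$ vertices.
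\end{lemma}
\begin{proof}
Let $uv \in M$. Suppose that both $u$ and $v$ have at least two unmatched neighbors. Then we can choose distinct unmatched $u',v'$ such that $uu',vv' \in H$, and replacing $uv$ with these two edges enlarges $M$, which is impossible. So one of $u,v$ has at most one unmatched neighbor, and we put this endpoint in $A$. The set $A$ and its neighbors then consist of at most $2\nu$ matched vertices and at most $\nu$ unmatched ones.
\end{proof}

\begin{lemma} \label{lem:localization}
Let $\Phi$ be a graph invariant, and suppose that $\nu = \nu(\Phi_k) \geq 1$. There are a set $U$ of at most $3\nu$ vertices and a restriction $g$ of $\Phi_k$ to a set of pairs inside $U$ such that at least $\nu!$ different matchings are contained in monomials of $g$.
\end{lemma}
\begin{proof}
Let $H$ be a monomial of $\Phi_k$ with a matching $M$ of size $\nu$. This is a maximum matching of $H$. Let $A$ be the set given by \Cref{lem:matching}, and let $U$ consist of $A$ and its neighbors in $H$. Let $K$ be the set of all pairs inside $U$ which meet $A$. Every edge of $H$ meeting $A$ belongs to $K$. In particular, $M \subseteq H \cap K$.

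By \Cref{lem:restriction}, there is a background $B \subseteq H \setminus K$ such that $H \cap K$ is a monomial of the restriction $g(S) = \Phi_k(S \cup B)$ to $K$. No edge of $B$ meets $A$.

Let $\sigma$ be a permutation of $[k]$ which fixes every vertex outside $A$. Then $\sigma(K) = K$ and $\sigma(B) = B$. Since $\Phi$ is an invariant, all $S \subseteq K$ satisfy
\[
 g(\sigma(S)) = \Phi_k(\sigma(S \cup B)) = \Phi_k(S \cup B) = g(S).
\]
Consequently $\sigma(H \cap K)$ is a monomial of $g$ as well, and it contains $\sigma(M)$. Each edge of $M$ has exactly one endpoint in $A$, so the $\nu!$ matchings $\sigma(M)$ are all different.
\end{proof}

\subsection{Vertex cover conclusion} \label{sec:conclusion}

We now compare the two counts.

\begin{proof}[Proof of main part of \Cref{thm:main-body}]
Let $\nu = \nu(\Phi_k)$ and $\delta = \delta(\Phi_k)$. If $\nu = 0$ then $\tau(\Phi_k) = 0$, so assume that $\nu \geq 1$. Let $U$ and $g$ be given by \Cref{lem:localization}.

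By \Cref{lem:restriction}, every monomial of $g$ is a subgraph of a monomial of $\Phi_k$. Its edges lie inside $U$, so there are at most $\delta|U| \leq 3\delta\nu$ of them. Thus the degree of $g$ is between $1$ and $3\delta\nu$. Since $g$ takes at most $a$ values, \Cref{lem:quantization} gives
\[
 (\nu/e)^\nu \leq \nu! \leq 8^{3(a-1)\delta\nu}.
\]
Taking $\nu$th roots, we get $\nu \leq e \cdot 2^{9(a-1)\delta}$. Therefore $\tau(\Phi_k) \leq 2\nu \leq 6 \cdot 2^{9(a-1)\delta}$.
\end{proof}

\subsection{Pivotal pairs} \label{sec:pivotal}

\begin{proof}[Proof of \Cref{lem:pivotal}]
Write $\nu = \nu(\Phi_k)$ and $\pi = \pi(\Phi_k)$. Both inequalities are trivial if $\Phi_k$ is constant, so assume that it is not.

Let $M$ be a matching of size $\nu$ contained in a monomial. By \Cref{lem:restriction}, some restriction $g$ of $\Phi_k$ to $M$ has degree $\nu$. Hence some level indicator of $g$ has degree $\nu$. By \Cref{thm:sensitivity}, it has an input with at least $\sqrt{\nu}$ sensitive variables. These variables are disjoint pivotal pairs of the corresponding graph, and so $\nu \leq \pi^2$.

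Now let $M$ consist of $\pi$ disjoint pivotal pairs of a graph $G$ on $[k]$, and let $g$ be the restriction of $\Phi_k$ to $M$ with background $G \setminus M$. Every monomial of $g$ is a matching contained in a monomial of $\Phi_k$, so $g$ has degree at most $\nu$. The indicator of the event $g = \Phi(G)$ has degree at most $(a-1)\nu$ and sensitivity $\pi$. By \Cref{thm:sensitivity}, $\pi \leq 2(a-1)^2\nu^2$.
\end{proof}

\subsection{Algorithms and reductions} \label{sec:algorithms}

\begin{proof}[Proof of \Cref{lem:algorithm}]
We can assume that $k \leq n$. For a graph $H$ on $[k]$, let $\inj(H,G)$ be the number of injections $[k] \to V(G)$ which map edges to edges. We first compute this number in polynomial time when $H$ has a vertex cover $C$ of size at most $t$.

Go over the at most $n^t$ injections of $C$ which map the edges inside $C$ to edges, and identify $C$ with its image. The \emph{type} of a vertex outside $C$, in either graph, is its set of neighbors in $C$. Suppose that $H$ has $k_P$ vertices of type $P$ and that $G$ has $n_Q$ vertices of type $Q$. A vertex of type $P$ may be mapped to a vertex of type $Q$ exactly when $P \subseteq Q$. The number of extensions is therefore
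\[
 \sum_{m} \prod_P \frac{k_P!}{\prod_Q m_{P,Q}!} \prod_Q \binom{n_Q}{m_Q} m_Q!, \qquad m_Q = \sum_P m_{P,Q}.
\]
Here $m$ ranges over the arrays of nonnegative integers supported on $P \subseteq Q$ which satisfy $\sum_Q m_{P,Q} = k_P$ for all $P$. There are at most $(k+1)^{4^t}$ such arrays.

A graph with a given vertex cover $C$ is determined up to isomorphism by the edges inside $C$ and the numbers $k_P$. Two $k$-vertex graphs $F,H$ are isomorphic if and only if $|F| = |H|$ and $\inj(F,H) > 0$. So we can compute a list $\mathcal{L}$, of size $k^{O(1)}$, containing one representative of each isomorphism class of $k$-vertex graphs with vertex cover number at most $t$. Grouping isomorphic terms in~\eqref{eq:mobius} and in the expansion of $\Phi_k$, we obtain
\[
 \widehat\Phi(H) = \sum_{F \in \mathcal{L}} (-1)^{|H|-|F|}\, \Phi(F) \frac{\inj(F,H)}{\inj(F,F)} \quad (H \in \mathcal{L}),
 \qquad
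 \sum_{|X| = k} \Phi(G[X]) = \sum_{H \in \mathcal{L}} \widehat\Phi(H) \frac{\inj(H,G)}{\inj(H,H)}.
\]
Both formulas can be evaluated in polynomial time given the values of $\Phi$ on $\mathcal{L}$.
\end{proof}

\begin{proof}[Proof of \Cref{lem:reduction}]
For $S \subseteq H$ and $I \subseteq [k]$, obtain $G_{S,I}$ from $G$ by keeping only the classes $V_i$ with $i \in I$, and only the edges between classes $V_i,V_j$ with $ij \in S$. Let $N_{S,I}$ be the answer to $\IndSub(\Phi)$ on $(G_{S,I},k)$.

A \emph{transversal} is a set $X$ with one vertex in each class. We identify $G[X]$ with a subgraph $F_X \subseteq H$. Inclusion--exclusion over $I$ cancels all $k$-sets other than transversals, and so
\[
 \sum_{S \subseteq H} \sum_{I \subseteq [k]} (-1)^{|H|-|S|+k-|I|} N_{S,I}
 = \sum_{X \text{ transversal}} \; \sum_{S \subseteq H} (-1)^{|H|-|S|} \Phi_k(S \cap F_X).
\]
If some $e \in H$ is missing from $F_X$, then the inner sum vanishes, as we see by pairing the sets $S$ which differ only in $e$. If $F_X = H$ then the inner sum is $\widehat\Phi(H)$. The total is thus $\widehat\Phi(H) \neq 0$ times the number of colorful copies.
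\end{proof}

\subsection{Relational structures} \label{sec:structures}

\begin{proof}[Proof of \Cref{thm:main-structures}]
We write $H^\circ$ for the Gaifman graph of a structure $H$, and define $\nu(\Phi_k)$ and $\delta(\Phi_k)$ using the Gaifman graphs of the monomials. Let $c$ bound the number of atoms with any given vertex set; it depends only on the signature.

Suppose first that $\tau(\Phi_k)$ is bounded. If $C$ is a vertex cover of $H^\circ$, then every atom of $H$ has at most one vertex outside $C$. Define the type of a vertex $v \notin C$ to be the set of atoms inside $C \cup \{v\}$ which involve $v$, with $v$ replaced by a placeholder. The number of types is bounded, and the proof of \Cref{lem:algorithm} applies with atoms in place of edges.

\smallskip

Next we bound $\nu = \nu(\Phi_k) \geq 1$ in terms of $\delta = \delta(\Phi_k)$. Choose a monomial $H$ such that $H^\circ$ has a matching $M$ of size $\nu$. Let $A$ be given by \Cref{lem:matching} applied to $H^\circ$, and let $U$ consist of $A$ and its neighbors, so that $|U| \leq 3\nu$. Let $K$ be the set of all atoms inside $U$ which meet $A$. Every atom of $H$ meeting $A$ lies in $K$, and so $M \subseteq (H \cap K)^\circ$.

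As in \Cref{lem:localization}, some restriction $g$ of $\Phi_k$ to $K$ has $H \cap K$ as a monomial and is invariant under all permutations of $A$. Hence $\nu!$ different matchings appear in the Gaifman graphs of monomials of $g$.

Let $S$ be a monomial of $g$. The graph $S^\circ$ on $U$ has density at most $\delta$. We can therefore order $U$ so that each vertex has at most $2\delta$ later neighbors, and it follows that $S^\circ$ has at most $4^\delta|U|$ nonempty cliques. The vertex set of each atom of $S$ is a clique, so $g$ has degree at most $3c4^\delta\nu$. Moreover, $S^\circ$ has at most $3\delta\nu$ edges, and so at most $2^{3\delta\nu}$ matchings. By \Cref{lem:quantization},
\[
 \nu! \leq 8^{3(a-1)c4^\delta\nu} \cdot 2^{3\delta\nu}.
\]
Taking $\nu$th roots bounds $\nu$, and with it $\tau(\Phi_k)$, in terms of $a$, $c$ and $\delta$.

\smallskip

Finally, suppose that $\tau(\Phi_k)$ is unbounded. By what we have just shown, the graphs $H^\circ$, where $H$ ranges over all monomials, form a decidable class of unbounded treewidth. Given a graph in this class, we can find a corresponding monomial $H$ by exhaustive search.

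Let $G$ be an $H^\circ$-colored graph. We build a structure on $V(G)$ as follows. For each atom of $H$, with vertex set $J$, and for each choice of pairwise adjacent vertices $v_i \in V_i$ for $i \in J$, we include the image of the atom under $i \mapsto v_i$. The arity is bounded, so this takes polynomial time. A transversal induces a substructure $F_X \subseteq H$, and $F_X = H$ exactly when $X$ is a colorful copy of $H^\circ$.

The inclusion--exclusion in the proof of \Cref{lem:reduction}, with $S$ ranging over sets of atoms of $H$, now counts these copies using an oracle for $\IndSub(\Phi)$. Hardness follows from \Cref{thm:colorful}.
\end{proof}

\section{Final remarks} \label{sec:remarks}

\paragraph{The exponent} For a graph property and fixed $k$, the proof of \Cref{lem:algorithm} counts induced subgraphs in time $n^{\tau+O(1)}$, where $\tau = \tau(\Phi_k)$. Under ETH, \Cref{thm:main-eth} shows that the exponent is $\Omega(\log \tau)$. Neither bound can be improved by more than a constant factor: the first is attained by cliques, and the second by the property in \Cref{thm:main-body}. The vertex cover number therefore decides tractability, but does not determine the exponent. Is the optimal exponent bounded by a polynomial in the largest treewidth of a monomial of $\Phi_k$? Our results give only an exponential bound.

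\paragraph{Modular counting} \Cref{lem:quantization} relies on Parseval's identity, and the analog of \Cref{thm:main} modulo $2$ fails. Consider the property that the adjacency matrix has odd determinant. For even $k$, perfect matchings have odd coefficients in $\Phi_k$. Nevertheless, the parity of the number of $k$-vertex induced subgraphs with this property can be read off the characteristic polynomial of $G$. It would be interesting to find an explicit criterion for counting induced subgraphs modulo a prime.

\begin{thebibliography}{99}

\bibitem{BEL}
M.~R. Best, P.~van Emde Boas, and H.~W. Lenstra, Jr.
A sharpened version of the Aanderaa--Rosenberg conjecture.
Report ZW 30/74, Mathematisch Centrum, Amsterdam, 1974.

\bibitem{CDM}
R.~Curticapean, H.~Dell, and D.~Marx.
Homomorphisms are a good basis for counting small subgraphs.
In \emph{STOC}, 2017.

\bibitem{CDN}
R.~Curticapean, S.~D\"oring, and D.~Neuen.
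Counting small induced subgraphs: Scorpions are easy but not trivial.
In \emph{ESA}, 2025.

\bibitem{CDNW}
R.~Curticapean, S.~D\"oring, D.~Neuen, and J.~Wang.
Can you link up with treewidth?
In \emph{STACS}, 2025.

\bibitem{CM}
R.~Curticapean and D.~Marx.
Complexity of counting subgraphs: Only the boundedness of the vertex-cover number counts.
In \emph{FOCS}, 2014.

\bibitem{CN}
R.~Curticapean and D.~Neuen.
Counting small induced subgraphs: Hardness via Fourier analysis.
In \emph{SODA}, 2025.

\bibitem{DJ}
V.~Dalmau and P.~Jonsson.
The complexity of counting homomorphisms seen from the other side.
\emph{Theoret. Comput. Sci.}, 329, 2004.

\bibitem{DRSW}
J.~D\"orfler, M.~Roth, J.~Schmitt, and P.~Wellnitz.
Counting induced subgraphs: An algebraic approach to \#W[1]-hardness.
\emph{Algorithmica}, 84, 2022.

\bibitem{DMW}
S.~D\"oring, D.~Marx, and P.~Wellnitz.
Counting small induced subgraphs with edge-monotone properties.
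In \emph{STOC}, 2024.

\bibitem{Filmus}
Y.~Filmus.
Junta threshold for low degree Boolean functions on the slice.
\emph{Electron. J. Combin.}, 30, 2023.

\bibitem{FR}
J.~Focke and M.~Roth.
Counting small induced subgraphs with hereditary properties.
In \emph{STOC}, 2022.

\bibitem{Huang}
H.~Huang.
Induced subgraphs of hypercubes and a proof of the sensitivity conjecture.
\emph{Ann. of Math.}, 190, 2019.

\bibitem{JM}
M.~Jerrum and K.~Meeks.
The parameterised complexity of counting connected subgraphs and graph motifs.
\emph{J. Comput. System Sci.}, 81, 2015.

\bibitem{NS}
N.~Nisan and M.~Szegedy.
On the degree of Boolean functions as real polynomials.
\emph{Comput. Complexity}, 4, 1994.

\bibitem{ODonnell}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{RSW}
M.~Roth, J.~Schmitt, and P.~Wellnitz.
Counting small induced subgraphs satisfying monotone properties.
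In \emph{FOCS}, 2020.

\end{thebibliography}

\end{document}
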